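# Maximal primitive subgroups of Cremona groups in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, which primitive connected linear algebraic groups of birational transformations are maximal. The proof rests on a description of the overgroups of a semisimple group whose stabiliser lies in no proper parabolic subgroup. The same description gives a maximality criterion for actions without a dense orbit. We work over the complex numbers.

## 1. Introduction

### 1.1. Aim and scope

A connected algebraic subgroup of $\mathrm{Bir}(X)$ is called *maximal* if no larger connected algebraic subgroup contains it. The maximal subgroups of $\mathrm{Bir}(\mathbb P^3)$ were listed by Enriques and Fano [EF98] and by Umemura [Ume80, Ume82, Ume85]. Blanc, Fanelli and Terpereau recovered most of the list from the geometry of $\mathbb P^1$-bundles and other Mori fibrations [BFT22, BFT23].

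For $n\ge4$, the maximal subgroups of $\mathrm{Bir}(\mathbb P^n)$ are known only in special families [Dem70, BF20, FZ24, Kol24]. Some connected subgroups lie in no maximal one [FFZ23, Kol24].

Mori fibrations say least about the groups that preserve no fibration at all. For such a group, every equivariant Mori fibre space is a terminal Fano variety of Picard rank one, and these varieties are not classified. Already in dimension three, [BFT23] leaves the general singular Fano case to Umemura's work. Our aim is to decide maximality for all these groups, in all dimensions. We do this by studying the stabiliser of a general point in a hypothetical larger group.

### 1.2. Summary of the classification

Simple groups are connected and may have a finite centre. Lie algebras are denoted by the corresponding Gothic letters.

**Definition 1.2.1.** A non-trivial connected linear algebraic subgroup $G\subset\mathrm{Bir}(X)$ is *primitive* if there is no $G$-equivariant dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$.

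By Rosenlicht's theorem on rational quotients, a primitive group has a dense orbit $G/H$. Primitivity then means that $H$ has finite index in every proper closed subgroup of $G$ containing it.

**Theorem A.** *Let $G\subset\mathrm{Bir}(X)$ be primitive, with dense orbit $G/H$. Exactly one of the following holds.*

1. *$G$ is not semisimple. Then $G$ is conjugate to a group of affine transformations of an affine space, and it is not maximal.*
2. *$G/H$ is a simple group $S$, and $G$ is generated by the left and right translations. Then $G$ is maximal if and only if $S$ is not isomorphic to any $\mathrm{PGL}_m$, $\mathrm{SO}_m$ or $\mathrm{Sp}_{2m}$.*
3. *$G$ is simple. Then $G$ is maximal if and only if $G/H$ is not, up to an automorphism of $G$, the open orbit in one of the flag varieties $Y$ below.*

| | $\mathfrak g$ | $\mathfrak h$ | $Y$ | conditions |
|---|---|---|---|---|
| (a1) | $\mathfrak{sp}_{2m}$ | parabolic | $\mathbb P^{2m-1}$ | $m\ge2$ |
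| (a2) | $\mathfrak{so}_{2m+1}$ | parabolic | $\mathrm{OG}(m,2m+1)$ | $m\ge3$ |
| (a3) | $\mathfrak g_2$ | parabolic | $Q^5$ | |
| (b1) | $\mathfrak{so}_m$ | $\mathfrak{so}_{m-1}$ | $Q^{m-1}$ | $m\ge5$ |
| (b2) | $\mathfrak{so}_m$ | $\mathfrak{so}_k\oplus\mathfrak{so}_{m-k}$ | $\mathrm{Gr}(k,m)$ | $m\ge3$, $m\ne4$, $0<k<m$ |
| (b3) | $\mathfrak{sp}_{2m}$ | $\mathfrak{sp}_{2k}\oplus\mathfrak{sp}_{2m-2k}$ | $\mathrm{Gr}(2k,2m)$ | $0<k<m$ |
| (b4) | $\mathfrak{sl}_m$ | $\mathfrak{so}_m$ | $\mathbb P(S^2\mathbb C^m)$ | $m\ge3$ |
| (b5) | $\mathfrak{sl}_{2m}$ | $\mathfrak{sp}_{2m}$ | $\mathbb P(\Lambda^2\mathbb C^{2m})$ | $m\ge3$ |
| (b6) | $\mathfrak e_6$ | $\mathfrak f_4$ | $\mathbb P^{26}$ | |
| (b7) | $\mathfrak f_4$ | $\mathfrak{so}_9$ | $E_6/P_1$ | |
| (b8) | $\mathfrak{sp}_8$ | $\mathfrak{sp}_4\oplus\mathfrak{sp}_4$ | $E_6/P_1$ | |
| (b9) | $\mathfrak{sl}_8$ | $\mathfrak{sp}_8$ | $E_7/P_7$ | |
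| (c1) | $\mathfrak g_2$ | $\mathfrak{sl}_3$ | $Q^6$ or $\mathbb P^6$ | |
| (c2) | $\mathfrak{so}_7$ | $\mathfrak g_2$ | $Q^7$ or $\mathbb P^7$ | |
| (d1) | $\mathfrak{sl}_2$ | $0$ | $Q^3$ | |
| (d2) | $\mathfrak{sl}_3$ | Cartan subalgebra | $Q^6$ | |
| (d3) | $\mathfrak{sp}_6$ | $\mathfrak{sl}_2^{\oplus3}$ | $Q^{12}$ | |
| (d4) | $\mathfrak f_4$ | $\mathfrak{so}_8$ | $Q^{24}$ | |

Here $Q^d$ is the smooth quadric of dimension $d$. In (b1), (c1) and (c2), the open orbit in the quadric is the unit sphere of the module of dimension $m$, $7$ and $8$ respectively. In (c1) and (c2), the open orbit in the projective space is the quotient of that sphere by $\pm1$. In (d1)–(d4), $Y$ is the invariant quadric of the irreducible orthogonal module of dimension $5$, $8$, $14$, $26$.

**Remark 1.2.2.** The primitive maximal subgroups of $\mathrm{Bir}(\mathbb P^n)$ are thus the maximal groups of Theorem A for which $G/H$ is rational of dimension $n$. Flag varieties, simple groups and symmetric spaces are rational. For instance, $\mathrm{SL}_3/\mathrm{SO}_3$, $G_2/\mathrm{SO}_4$ and $E_8/(E_7\cdot\mathrm{SL}_2)$ give maximal subgroups of $\mathrm{Bir}(\mathbb P^n)$ for $n=5,8,112$. The quotient of the first space by the centre of $\mathrm{SL}_3$ is in (b4), so maximality is not a property of the pair of Lie algebras.

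The main tool applies well beyond primitive groups. A closed subgroup of a semisimple group is called *irreducible* if it lies in no proper parabolic subgroup. We write $R(\,\cdot\,)$ for the radical.

**Theorem B.** *Let $G$ be a non-trivial connected reductive group acting faithfully on $X=G/H$, where $H$ is reductive.*

1. *If $G$ is maximal, then $G$ is semisimple and $H$ is irreducible.*
2. *Assume that $G$ is semisimple and $H$ is irreducible. Let $G'\supset G$ be a connected algebraic subgroup of $\mathrm{Bir}(X)$, with dense orbit $G'/H'\supset X$. Then $G'$ is semisimple, and there is a parabolic subgroup $P\subseteq G'$ such that $R(P)\subset H'\subset P$ and $H'/R(P)$ is reductive. Moreover, $X$ is the full preimage in $G'/H'$ of an affine open $G$-orbit of $G'/P$. In particular, $G$ lies in a maximal subgroup.*
3. *If $G$ is of type $E_8$, then $G$ is maximal if and only if $H$ is irreducible.*

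We also treat actions without a dense orbit. Let $G$ be semisimple and let $\hat H\subsetneq G$ be irreducible. Let $H\subset\hat H$ be a closed normal subgroup of finite index such that $N_G(H)/H$ is finite and $G$ acts faithfully on $G/H$. Let $\Gamma=\hat H/H$ act faithfully on a quasi-projective variety $B$ such that $B/\Gamma$ is rationally connected, and put
$$X=(G/H\times B)/\Gamma .$$

**Theorem C.** *Assume that $B$ is not ruled. Then $G$ fails to be maximal in $\mathrm{Bir}(X)$ if and only if it lies in a larger connected algebraic subgroup of $\mathrm{Bir}(G/H)$ that commutes with $\Gamma$.*

*In particular, if $\Gamma\neq1$ and $G$ acts primitively on $G/\hat H$, then $G$ is maximal in $\mathrm{Bir}(X)$ unless $(\mathfrak g,\mathfrak h)$ is $(\mathfrak g_2,\mathfrak{sl}_3)$ or $(\mathfrak{so}_7,\mathfrak g_2)$.*

**Remark 1.2.3.** These results do not classify all maximal subgroups. Imprimitive groups with a non-affine general orbit are not considered. For a general irreducible $H$, Theorem B is a reduction and not a list. We also do not decide which varieties $G/H$ are rational.

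### 1.3. Comparison with earlier classifications

In dimension three, Theorem A leaves four maximal groups: those of $\mathbb P^3$ and $Q^3$, and $\mathrm{PGL}_2$ with octahedral or icosahedral stabiliser. These are Umemura's classes (P1), (P2), (E1), (E2). The tetrahedral case is (d1). The automorphism groups of the Schwarzenberger bundles $\mathcal S_b$, $b\ge2$, of [BFT22] fall under Theorem B. Theorem C contains the maximality of the groups of the Umemura quadric fibrations with at least four branch points, proved in all dimensions by Floris and Zikas [FZ24].

The three types in Theorem A go back to Morozov; see [Dra12]. The exceptions (a) are those of Onishchik and Demazure [Oni62, Dem77]. The spaces (b) and the exceptions in (2) are complexifications of symmetric $R$-spaces [KN64]. Nagano's theorem on transformation groups of compact symmetric spaces [Nag65] is the real analogue of Theorem A for symmetric pairs.

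Open orbits of reductive groups on flag varieties were studied by Kimel'fel'd [Kim87] and, for isotropic Grassmannians, by Rizzoli [Riz23]. Our §4.6 overlaps with their work, but primitivity lets us argue directly. For finite permutation groups, the analogue of Theorem A is due to Liebeck, Praeger and Saxl [LPS87].

### 1.4. Overview of the proof

A larger group could a priori have a unipotent radical of any dimension. In §3 we show that the orbits of a radical would produce a non-zero $H$-invariant vector in $\mathfrak g/\mathfrak h$. Applied to the larger group and to its parabolic subgroups, this gives Theorem B(2).

For a primitive group, the larger group can then be taken simple, with a reductive or maximal parabolic stabiliser. Section 4 examines both cases. In §5 we apply the argument of §3 at the geometric generic point of $B$. Section 6 concludes.

## 2. Preliminaries

Subsection 2.2 holds over any algebraically closed field of characteristic zero. Reductive subgroups may be disconnected.

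### 2.1. Enlargements

**Definition 2.1.1.** An *enlargement* of $(G,H)$ is a pair $(G',H')$, where $G'\supset G$ is a connected linear algebraic group and $H'\subset G'$ is a closed subgroup with $G\cap H'=H$ and $\dim G'/H'=\dim G/H$. It is *faithful* if $G'$ acts faithfully on $G'/H'$. It is *minimal* if it is faithful and $G$ is a maximal proper connected closed subgroup of $G'$.

Connected algebraic groups of birational maps of a rationally connected variety are linear [BFT23, Proposition B]. By Weil's regularisation theorem, the connected algebraic overgroups of $G$ in $\mathrm{Bir}(G/H)$ therefore correspond to the faithful enlargements. Thus $G$ is maximal if and only if $(G,H)$ has no minimal enlargement.

### 2.2. Reductive and irreducible subgroups

We use four standard facts.

- **(F1)** [BT71] A closed subgroup $K$ of a connected reductive group lies in a parabolic subgroup $P(K)$ with $R_u(K)\subset R_u(P(K))$. The construction commutes with conjugation and with field automorphisms. In particular, $P(K)$ is proper if $K$ is not reductive.
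- **(F2)** [Mos56] A linear algebraic group has Levi subgroups, and every reductive subgroup is conjugate into a given one by an element of the unipotent radical.
- **(F3)** [Lun73] If a reductive group acts on a smooth affine variety with a fixed point and a dense orbit, then the variety is equivariantly isomorphic to a module.
- **(F4)** [Oni69] If $K,H'$ are reductive subgroups of a connected reductive group $L$, and $K$ has an open orbit in $L/H'$, then $K$ is transitive on $L/H'$.

The Lie algebra of $N_G(H)/H$ is $(\mathfrak g/\mathfrak h)^H$.

**Lemma 2.2.1.** *Let $G$ be semisimple.*

1. *If $H$ is irreducible, then every closed subgroup containing $H$ is reductive, and $\mathfrak g^H=0=(\mathfrak g/\mathfrak h)^H$.*
2. *If $H$ is reductive and $(\mathfrak g/\mathfrak h)^H=0$, then $H$ has finitely many fixed points in every homogeneous $G$-variety.*

*Proof.* (1) The first assertion follows from (F1). The centraliser of $H$ is then reductive. It contains no non-trivial torus, since the centraliser of such a torus lies in a proper parabolic subgroup. Hence $\mathfrak g^H=0$, and $(\mathfrak g/\mathfrak h)^H=0$ by complete reducibility.

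(2) The tangent space to the fixed locus at $y$ is $(\mathfrak g/\mathfrak g_y)^H$, which is a quotient of $(\mathfrak g/\mathfrak h)^H$. ∎

### 2.3. Four classical lists

**(L1) Factorisations** ([Oni62]; see [KKPS17, Proposition 2.5]). Let a simple Lie algebra $\mathfrak g'$ be the sum of proper reductive subalgebras $\mathfrak a,\mathfrak b$. Up to order and automorphisms, the possibilities are as follows, where $\mathfrak z\subset\mathbb C$ and $\mathfrak f\subset\mathfrak{sl}_2$ is reductive.

| $\mathfrak g'$ | $\mathfrak a$ | $\mathfrak b$ | $\mathfrak a\cap\mathfrak b$ |
|---|---|---|---|
| $\mathfrak{sl}_{2m}$, $m\ge2$ | $\mathfrak{sp}_{2m}$ | $\mathfrak{sl}_{2m-1}\oplus\mathfrak z$ | $\mathfrak{sp}_{2m-2}\oplus\mathfrak z$ |
| $\mathfrak{so}_{2m}$, $m\ge4$ | $\mathfrak{so}_{2m-1}$ | $\mathfrak{sl}_m\oplus\mathfrak z$ | $\mathfrak{sl}_{m-1}\oplus\mathfrak z$ |
| $\mathfrak{so}_{4m}$, $m\ge2$ | $\mathfrak{so}_{4m-1}$ | $\mathfrak{sp}_{2m}\oplus\mathfrak f$ | $\mathfrak{sp}_{2m-2}\oplus\mathfrak f$ |
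| $\mathfrak{so}_7$ | $\mathfrak g_2$ | $\mathfrak{so}_5\oplus\mathfrak z$ | $\mathfrak{sl}_2\oplus\mathfrak z$ |
| $\mathfrak{so}_7$ | $\mathfrak g_2$ | $\mathfrak{so}_6$ | $\mathfrak{sl}_3$ |
| $\mathfrak{so}_8$ | $\mathfrak{so}_7$ | $\mathfrak{spin}_7$ | $\mathfrak g_2$ |
| $\mathfrak{so}_{16}$ | $\mathfrak{so}_{15}$ | $\mathfrak{spin}_9$ | $\mathfrak{spin}_7$ |

**(L2) Exceptional groups** [Dyn52]. The table lists the maximal connected subgroups that are simple or have exactly two simple factors of the same type. It also gives the smallest dimension of a flag variety.

| $G'$ | subgroups | dimension |
|---|---|---|
| $G_2$ | $A_1,\ A_2,\ A_1A_1$ | 5 |
| $F_4$ | $A_1,\ B_4,\ A_2A_2$ | 15 |
| $E_6$ | $A_2,\ G_2,\ C_4,\ F_4$ | 16 |
| $E_7$ | $A_1,\ A_2,\ A_7,\ A_1A_1$ | 27 |
| $E_8$ | $A_1,\ B_2,\ A_8,\ D_8,\ A_4A_4$ | 57 |

**(L3) Grassmannians** [SK77, §7, Table I]. Let $\mathfrak g\subsetneq\mathfrak{sl}(V)$ be simple and irreducible, with $V$ not self-dual. Suppose that $G$ has an open orbit with reductive stabiliser in $\mathrm{Gr}(k,V)$, where $k\le\frac12\dim V$. Then $V\otimes\mathbb C^k$ is a reduced regular prehomogeneous space for $G\times\mathrm{GL}_k$. Up to duality, $(\mathfrak g,V,k;\mathfrak h)$ is one of:

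- (i) $(\mathfrak{sl}_m,S^2,1;\mathfrak{so}_m)$, $(\mathfrak{sl}_{2m},\Lambda^2,1;\mathfrak{sp}_{2m})$ with $m\ge3$, and $(\mathfrak e_6,\mathbb C^{27},1;\mathfrak f_4)$;
- (ii) $(\mathfrak{sl}_7,\Lambda^3,1;\mathfrak g_2)$, $(\mathfrak{sl}_8,\Lambda^3,1;\mathfrak{sl}_3)$, $(\mathfrak{sl}_5,\Lambda^2,3;\mathfrak{sl}_2)$, $(\mathfrak{sl}_6,\Lambda^2,2;\mathfrak{sl}_2^{\oplus3})$;
- (iii) $(\mathfrak{so}_{14},\mathbb C^{64},1;\mathfrak g_2^{\oplus2})$, $(\mathfrak{so}_{10},\mathbb C^{16},2;\mathfrak g_2\oplus\mathfrak{sl}_2)$, $(\mathfrak{so}_{10},\mathbb C^{16},3;\mathfrak{sl}_2^{\oplus2})$;
- (iv) $(\mathfrak e_6,\mathbb C^{27},2;\mathfrak{so}_8)$, $(\mathfrak{sl}_3,S^2,2;0)$, $(\mathfrak{sl}_5,\Lambda^2,4;0)$.

**(L4) Small self-dual modules** [SK77, §3], [Lüb01], [PV94]. Let $\mathfrak g$ be simple and let $V$ be an irreducible module of dimension $N\le\dim\mathfrak g+2$.

- If $\mathfrak g\subsetneq\mathfrak{sp}(V)$, then $(\mathfrak g,N)$ is $(\mathfrak{sl}_2,4)$, $(\mathfrak{sp}_6,14)$, $(\mathfrak{sl}_6,20)$, $(\mathfrak{so}_{11},32)$, $(\mathfrak{so}_{12},32)$, $(\mathfrak e_7,56)$ or $(\mathfrak{so}_{13},64)$.
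- If $\mathfrak g\subsetneq\mathfrak{so}(V)$ and $N\ge7$, then $V$ is the adjoint module, or $(\mathfrak g,N)$ is $(\mathfrak{sp}_{2m},2m^2-m-1)$ with $m\ge3$, $(\mathfrak f_4,26)$, $(\mathfrak g_2,7)$, $(\mathfrak{so}_7,8)$ or $(\mathfrak{so}_9,16)$. The dimension of $V/\!/G$ is respectively $\operatorname{rk}\mathfrak g$, $m-1$, $2$, $1$, $1$, $1$.

## 3. Enlargements of affine homogeneous spaces

This section holds over any algebraically closed field of characteristic zero. We need this generality in §5.

### 3.1. Removal of radicals

**Proposition 3.1.1.** *Let $H\subset G$ be reductive with $(\mathfrak g/\mathfrak h)^H=0$, and let $(G',H')$ be an enlargement. Let $Q\subset G'$ be a connected closed subgroup containing $H'$. If $K=G\cap R(Q)H'$ is reductive, then $R(Q)\subset H'$.*

*Proof.* Write $R=R(Q)$ and $U=R_u(Q)$. The variety $F=RH'/H'$ is the fibre of $G'/H'\to G'/RH'$ through the base point. It is irreducible, and it meets the open set $G/H$ in $K/H$. So $K/H$ is open and dense in $F$. We show that $F$ is a point.

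Since $R/U$ is central in $Q/U$, the group $UH'$ is normal in $RH'$, and the quotient $T$ is a torus. The homomorphism $K\to T$ has dense image and is trivial on $H$. It induces a surjection from $\mathfrak k/\mathfrak h$ onto the trivial $H$-module $\mathfrak t$. As $H$ is reductive and $(\mathfrak k/\mathfrak h)^H=0$, the torus $T$ is trivial. Hence $U$ is transitive on $F$, so $F$ is smooth and affine.

The group $U\rtimes K$ acts on $F$. The stabiliser of a point maps onto $K$ with unipotent kernel, so by (F2) it contains a conjugate of $K$. Thus $K$ has a fixed point in $F$, and by (F3) we may identify $F$ with a $K$-module.

Let $w\in F$ be the base point. Its orbit is open, so $F\simeq\mathfrak k/\mathfrak h$ as $H$-modules. But $w$ is fixed by $H$, hence $w=0$. The open orbit is then a point, and so is $F$. ∎

**Corollary 3.1.2.** *Theorem B(2) holds.*

*Proof.* By Lemma 2.2.1, Proposition 3.1.1 applies to every $Q$. Taking $Q=G'$ gives $R(G')\subset H'$, so $R(G')=1$ by faithfulness.

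Now take for $Q$ a parabolic subgroup $P$ that is minimal among those containing $H'$. Then $R(P)\subset H'$, and $H'/R(P)$ is irreducible in $P/R(P)$, hence reductive.

The group $K=G\cap P$ is reductive, so $G/K$ is an affine open orbit in $G'/P$. Moreover, $K$ has an open orbit in the fibre $P/H'$, and it is transitive there by (F4). Thus $X$ is the preimage of $G/K$.

Finally, a torus acting faithfully on $X$ has dimension at most $\dim X$. The semisimple groups $G'$ therefore have bounded dimension, and one of largest dimension is maximal. ∎

### 3.2. Two ways of enlarging a reductive group

**Lemma 3.2.1.** *Theorem B(1) holds.*

*Proof.* Suppose that $G$ has a central subgroup $D\simeq\mathbb G_m$. It acts freely on $X$, so $X$ is the complement of the zero section in a $G$-linearised line bundle over the affine variety $G/DH$. Choose a non-zero finite-dimensional $G$-module $V$ of sections. As for the $\mathbb P^1$-bundles of [BFT22, Kol24], it acts by translations along the fibres. This unipotent group is normalised by $G$, so it is not contained in $G$. Hence $G$ is not maximal.

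Suppose now that $H$ lies in a proper parabolic subgroup $P$. By (F2), we can write $P=U\rtimes L$ with $H\subset L$. Let $P^-$ be the opposite parabolic subgroup. The group $G\times G$ acts on
$$G/UH\times G/P^-.$$
This variety has dimension $\dim X$, and the stabiliser of its base point in the diagonal is $UH\cap P^-=H$. So $G\times G$ acts birationally on $X$, extending $G$. The factor $1\times G$ acts trivially on $G/P$ and non-trivially on $G/P^-$, whereas $G$ has the same kernel on both. The image of $G\times G$ is therefore larger than $G$. ∎

## 4. Primitive groups

### 4.1. The three types

**Lemma 4.1.1.** *A primitive group is of one of the three types of Theorem A. If it is semisimple, then $H$ is either irreducible or a maximal parabolic subgroup.*

*Proof.* A non-trivial connected normal subgroup $A$ is not contained in $H$. By primitivity $AH=G$, so $A$ is transitive.

If $G$ is not semisimple, choose $A$ commutative and minimal. It then acts simply transitively. If $A$ is a vector group, $G=A\rtimes H$ acts on it by affine maps. If $A$ is a torus, it is central, and $G=A=\mathbb G_m$.

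If $G$ is semisimple but not simple, consider one simple factor $S$ and the product of the others. These are commuting transitive groups, so both act simply transitively. Identifying $G/H$ with $S$, they become the left and the right translations.

Finally, if $H$ lies in a proper parabolic subgroup $P$, it has finite index there. Since $P$ is connected, $H=P$, and $P$ is maximal. ∎

We call the second type *diagonal*. **Until the end of §4, $G$ is primitive and semisimple, and $H$ is irreducible.** We fix an $H$-stable decomposition $\mathfrak g=\mathfrak h\oplus\mathfrak q$. When speaking of other modules, we pass to a finite cover of $G$ if needed.

**Lemma 4.1.2.**

1. *$\mathfrak q$ contains no $H$-stable line.*
2. *If $A\ne1$ is a closed normal subgroup of $H$, then $\mathfrak q^A=0$. In particular, $H$ acts faithfully on every non-zero submodule of $\mathfrak q$.*
3. *Let $\mathfrak h\neq0$ be semisimple. If $\mathfrak g=\mathfrak{sl}(E)$, then $E$ is an irreducible $\mathfrak h$-module. If $\mathfrak g=\mathfrak{so}(E)$, then $E$ is an orthogonal sum of pairwise non-isomorphic irreducible $\mathfrak h$-modules $E_i$, and $\mathfrak h=\bigoplus\mathfrak{so}(E_i)$ if there is more than one.*

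*Proof.* (1) The stabiliser in $G$ of such a line contains $H$, and its Lie algebra contains the line. So it is all of $G$, which is impossible for a semisimple group.

(2) The normaliser of $A$ contains $H$, and it is proper by faithfulness. Its Lie algebra, which contains $\mathfrak g^A$, is therefore $\mathfrak h$.

(3) By (2) with $A=H^\circ$, the centraliser of $\mathfrak h$ in $\mathfrak g$ is zero. This gives the assertions on $E$. In the orthogonal case $H$ permutes the $E_i$, so it normalises $\bigoplus\mathfrak{so}(E_i)\supset\mathfrak h$. Primitivity gives the last assertion. ∎

**From now on, $(G',H')$ is a minimal enlargement of $(G,H)$.** The group $G'$ is primitive, and it is semisimple by Corollary 3.1.2.

**Lemma 4.1.3.** *The group $G'$ is simple.*

*Proof.* Otherwise $G'/H'$ is a simple group $S$ and $\mathfrak g'=\mathfrak s\oplus\mathfrak s$. By (F4), $G$ is transitive on $S$. It cannot be diagonal, since then $\dim G=\dim G'$.

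So $G$ is simple, of dimension at least $\dim S$. Hence $\mathfrak g$ is a factor of $\mathfrak g'$ or the graph of an automorphism $\varphi$ of $\mathfrak s$. A factor is not a maximal subalgebra. In the second case, the isotropy algebra at $1\in S$ is $\mathfrak s^\varphi\ne0$. This contradicts transitivity, as $\dim G=\dim S$. ∎

### 4.2. Reductive stabilisers

**Proposition 4.2.1.** *If $H'$ is not parabolic, then $G/H$ is one of the four spaces in (c1), (c2).*

*Proof.* By Lemma 4.1.1, $H'$ is irreducible, hence reductive. So $\mathfrak g'=\mathfrak g+\mathfrak h'$ occurs in (L1), with $\mathfrak h=\mathfrak g\cap\mathfrak h'$. Recall that $\mathfrak g$ is simple or diagonal, and use $\mathfrak{so}_5=\mathfrak{sp}_4$ and $\mathfrak{so}_6=\mathfrak{sl}_4$.

Apart from $(\mathfrak g_2,\mathfrak{sl}_3)$ and $(\mathfrak{so}_7,\mathfrak g_2)$, the possible pairs $(\mathfrak g,\mathfrak h)$ are the following. In each case $H$ lies in a proper subgroup of larger dimension.

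- $(\mathfrak{sp}_{2m},\mathfrak{sp}_{2m-2}\oplus\mathfrak z)$, $(\mathfrak{sl}_{2m-1},\mathfrak{sp}_{2m-2})$, $(\mathfrak{sl}_m,\mathfrak{sl}_{m-1})$, $(\mathfrak{so}_{2m-1},\mathfrak{sl}_{m-1}\oplus\mathfrak z)$ and $(\mathfrak{so}_9,\mathfrak{spin}_7)$. Take the stabiliser of the subspace of the natural module killed by $[\mathfrak h,\mathfrak h]$.
- $(\mathfrak{so}_{4m-1},\mathfrak{sp}_{2m-2}\oplus\mathfrak f)$ and $(\mathfrak{so}_{15},\mathfrak{spin}_7)$. Take the stabiliser of the decomposition $\mathbb C^{4m-4}\perp\mathbb C^3$, respectively $\mathbb C^8\perp\mathbb C^7$, which is determined by $\mathfrak h$.
- $(\mathfrak g_2,\mathfrak{sl}_2\oplus\mathfrak z)$. Take the normaliser $\mathrm{SO}_4$ of $[\mathfrak h,\mathfrak h]$.

In the two remaining cases $H^\circ$ has index two in its normaliser in $G_2$, respectively $\mathrm{Spin}_7$. So $G/H$ is the sphere or its quotient by $\pm1$. ∎

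**In the rest of §4, $H'=P$ is a maximal parabolic subgroup.** By (F2), $H$ lies in a Levi subgroup of $P$. Let $\mathfrak g'=\bigoplus\mathfrak g'_i$ be the associated grading, with $\mathfrak p=\mathfrak g'_{\ge0}$. As $H$-modules,
$$\mathfrak q\simeq\mathfrak g'/\mathfrak p\simeq\bigoplus_{i<0}\mathfrak g'_i. \tag{4.1}$$

### 4.3. Exceptional flag varieties

**Proposition 4.3.1.** *If $G'$ is exceptional, then $G/H$ is one of (b7)–(b9).*

*Proof.* We have $\dim G'/P\le\dim G$, and $\dim G'/P=\frac12\dim G$ in the diagonal case. By (L2), either $G$ is a simple symmetric subgroup, or the inclusion is $A_2\subset G_2$ or $A_8\subset E_8$.

For $A_2\subset G_2$ we have $\dim H=3$, so $\mathfrak h=\mathfrak{so}_3$ by Lemma 4.1.2(3). Then $\mathfrak q$ is irreducible. This contradicts (4.1), since $\mathfrak g'_{-2}\ne0$.

For $A_8\subset E_8$, the flag varieties of dimension at most $80$ have dimension $57$ and $78$. In the first case $\mathfrak g'_{-2}$ is a line, against Lemma 4.1.2(1). In the second case $H^\circ$ is a two-dimensional torus, which is centralised by a maximal torus of $G$. This contradicts Lemma 4.1.2(2).

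Now let $\mathfrak g$ be the fixed algebra of an involution $\theta$. The grading element $z$ is fixed by $H$, so $z+\theta z\in\mathfrak g^H=0$. Hence $\theta$ exchanges $\mathfrak g'_i$ and $\mathfrak g'_{-i}$, and
$$\mathfrak g=\mathfrak h\oplus\bigoplus_{i>0}(1+\theta)\mathfrak g'_i .$$
Consider the automorphism acting by $(-1)^i$ on $\mathfrak g'_i$. Its centraliser in $G$ contains $H$, and its Lie algebra is the sum of $\mathfrak h$ and the terms with $i$ even. Primitivity forces $\mathfrak g'_2=0$.

Thus $G'/P$ is $E_6/P_1$, $E_6/P_6$ or $E_7/P_7$. For $E_6$ the involution $\theta$ is outer and identifies the first two as $G$-varieties. The subgroups $F_4$, $C_4$ and $A_7$ give (b7), (b8) and (b9). ∎

### 4.4. Direct sums and tensor products

It remains to treat $\mathfrak g'=\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$, where $N=\dim V$ is at least $3$, $4$ or $7$ respectively. The group $P$ stabilises a subspace $W$ of dimension $k$, which is isotropic in the last two cases. In those cases
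$$\dim G'/P=\tfrac12k(2N-3k+\varepsilon), \tag{4.2}$$
with $\varepsilon=1$ for $\mathfrak{sp}$ and $\varepsilon=-1$ for $\mathfrak{so}$. In all three cases $\dim G'/P\ge N-2$.

**Lemma 4.4.1.** *If $V$ is a reducible $G$-module, then $G/H$ is in (b1), or it is diagonal with $S=\mathrm{SO}_m$ or $\mathrm{Sp}_{2m}$.*

*Proof.* Being semisimple and maximal in $G'$, the group $G$ lies in no proper parabolic subgroup. So $V=V_1\perp V_2$, and $G$ is the image of $\mathrm{SO}(V_1)\times\mathrm{SO}(V_2)$ or of $\mathrm{Sp}(V_1)\times\mathrm{Sp}(V_2)$. The subspaces $W\cap V_i$ are isotropic and $H$-stable. They vanish because $H$ is irreducible.

If $G$ is simple, one summand is a line. Then $k=1$ and we obtain (b1).

If $G$ is diagonal, both $V_i$ are irreducible under $H^\circ$. So $W$ projects isomorphically to each, and it is the graph of an anti-isometry $V_1\to V_2$. Its orbit is $\mathrm{SO}(V_1)$ or $\mathrm{Sp}(V_1)$ with the two-sided action. ∎

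**Lemma 4.4.2.** *If $V$ is irreducible and $G$ is diagonal, then $S=\mathrm{PGL}_d$ for some $d$.*

*Proof.* Write $V=V_1\otimes V_2$, and let $d$ be the least dimension of a non-trivial $\mathfrak s$-module. Then
$$d^2-2\le N-2\le\dim G'/P=\dim\mathfrak s\le d^2-1 .$$
So $\mathfrak s=\mathfrak{sl}_d$ and $\dim V_1=\dim V_2=d$. For $d\ge3$ the module $V$ is not self-dual, and for $d=2$ it is orthogonal of dimension $4$. Hence $\mathfrak g'=\mathfrak{sl}(V)$. As $\dim G'/P=N-1$, the variety $G'/P$ is the projective space of $d\times d$ matrices. ∎

We may now assume that $G$ is simple and $V$ is irreducible.

### 4.5. Ordinary Grassmannians

**Proposition 4.5.1.** *If $\mathfrak g'=\mathfrak{sl}(V)$, then $G/H$ is one of (b2)–(b6).*

*Proof.* If $V$ is self-dual, the maximality of $G$ in $G'$ gives $\mathfrak g=\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. The radical of $W$ is isotropic and $H$-stable, hence zero. This gives (b2) and (b3).

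Otherwise we may assume $k\le N/2$ by duality, and (L3) applies. Its part (i) gives (b4)–(b6). We exclude the other parts, writing $E$ for the natural module when $\mathfrak g$ is classical.

(ii) By Lemma 4.1.2(3), $E$ is an irreducible $\mathfrak h$-module. This excludes $\mathfrak{sl}_2^{\oplus3}\subset\mathfrak{sl}_6$. In the other three cases $E$ has an $\mathfrak h$-invariant quadratic form, unique up to a scalar. So $H$ normalises $\mathfrak{so}(E)\supsetneq\mathfrak h$, against primitivity.

(iii) None of the three algebras $\mathfrak h$ has a faithful irreducible orthogonal module of dimension $\dim E$. None has the form $\bigoplus\mathfrak{so}(E_i)$ with $\sum\dim E_i=\dim E$ and at most one $E_i$ a line. This contradicts Lemma 4.1.2(3).

(iv) The subalgebra $\mathfrak{so}_8\subset\mathfrak e_6$ is unique up to conjugacy and is centralised by a two-dimensional torus [Dyn52]. This contradicts Lemma 4.1.2(2).

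A general pencil of conics has a unique common self-polar triangle. So in the second case the finite group $H$ normalises a maximal torus of $\mathrm{PGL}_3$.

In the third case $H\subset\mathrm{PGL}_5$ is the symmetric group $\mathfrak S_5$ [WY92]. Its Schur multiplier has order two, so a projective representation of degree five is linear. All linear representations of $\mathfrak S_5$ are orthogonal, so $H\subset\mathrm{PO}_5$. Neither of the last two actions is primitive. ∎

### 4.6. Isotropic Grassmannians

Since $N-2\le\dim G'/P\le\dim G$, the module $V$ occurs in (L4). The expression (4.2) is concave in $k$, so on any range of $k$ it is smallest at an end point.

**Proposition 4.6.1.** *If $\mathfrak g'=\mathfrak{sp}(V)$, then $G/H$ is (d1).*

*Proof.* By (4.1), $S^2W^*$ is a submodule of $\mathfrak q$. So $k\ge2$ by Lemma 4.1.2(1). Comparing (4.2) with $\dim G$ leaves only $k=2$ and
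$$(\mathfrak g,N,\dim H)=(\mathfrak{sl}_2,4,0),\quad(\mathfrak{sl}_6,20,0),\quad(\mathfrak{so}_{12},32,7),\quad(\mathfrak e_7,56,26).$$
In the first case $G'/P$ is the invariant quadric in $\mathbb P(S^4\mathbb C^2)$, which is (d1). By Lemma 4.1.2(2), $H$ acts faithfully on $S^2W^*$. So $\dim H\le4$, and the last two cases are excluded.

In the second case $H$ is a finite subgroup of $\mathrm{PGL}_6$. Its centre is trivial by Lemma 4.1.2(2), because every element of $G$ has a non-zero fixed vector in $\mathfrak g=\mathfrak q$. Hence $H$ embeds in $\mathrm{PGL}(W)=\mathrm{PGL}_2$.

On the other hand, $H$ has an irreducible projective representation of degree six. Among the finite subgroups of $\mathrm{PGL}_2$, only the icosahedral group has one, namely the restriction of $S^5\mathbb C^2$. Then $H$ lies in a subgroup $\mathrm{PGL}_2\subset\mathrm{PGL}_6$, against primitivity. ∎

**Proposition 4.6.2.** *If $\mathfrak g'=\mathfrak{so}(V)$, then $G/H$ is one of (b1), (c1), (d2)–(d4).*

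*Proof.* Triality reduces the case $(\mathfrak{so}_7,8)$ to Lemma 4.4.1, so we discard it. By (4.1), $\Lambda^2W^*$ is a submodule of $\mathfrak q$. So $k\ne2$ by Lemma 4.1.2(1).

*Case $k=1$.* The open orbit in the quadric is affine. Its complement is therefore a divisor, cut out by an invariant polynomial independent of the quadratic form. Also, $G$ has an orbit of codimension at most two in $V$. Thus $\dim V/\!/G=2$.

By (L4), we are in (d2)–(d4), or $V$ is the adjoint module of $\mathfrak{so}_5$ or $\mathfrak g_2$. In these last two cases a general isotropic vector is regular semisimple, so $H^\circ$ is a maximal torus. Then $H$ normalises the subgroup generated by the long root subgroups, against primitivity.

*Case $k\ge3$.* As $P$ is maximal, $k\ne\frac N2-1$. Comparing (4.2) with $\dim G$ leaves
$$(\mathfrak g,N,k)=(\mathfrak g_2,7,3),\ (\mathfrak{sl}_3,8,4),\ (\mathfrak{so}_9,16,3),\ (\mathfrak{so}_9,16,8),\ (\mathfrak{so}_5,10,5),\ (\mathfrak{sp}_6,14,7).$$

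In the first two cases $G'/P$ is the quadric of an eight-dimensional spin module. This module restricts to $\mathbb C^7\oplus\mathbb C$ for $\mathfrak g_2$, and to the adjoint module for $\mathfrak{sl}_3$. We obtain (c1) and (d2).

For $\mathfrak g=\mathfrak{so}(E)$ with $\dim E=9$, we have $\dim H=3$ if $k=3$, and $\dim H=8$ if $k=8$. Suppose that $H^\circ$ has a non-trivial connected centre. Its fixed space in $E$ is $H$-stable, proper, non-degenerate and of odd dimension. The stabiliser of this space has dimension at least $16$, against primitivity.

So $\mathfrak h$ is $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$, and Lemma 4.1.2(3) shows that $E$ is irreducible. Then $\mathfrak h$ is a principal $\mathfrak{sl}_2$ and $k=3$. But $V\simeq S^{10}\mathbb C^2\oplus S^4\mathbb C^2$ has no three-dimensional submodule.

In the last two cases, $H$ is a finite subgroup of $G=\mathrm{SO}_5=\mathrm{PSp}_4$ or $G=\mathrm{PSp}_6$. These groups act linearly on $V$. As $H$-modules,
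$$V\simeq W\oplus W^*,\qquad \mathfrak g\simeq\Lambda^2W^*.$$
An involution of $H$ with trace $\chi$ on $W$ therefore has traces $\big(2\chi,\frac12(\chi^2-k)\big)$ on $(V,\mathfrak g)$. We compare this with the involutions of $G$.

- In $\mathrm{SO}_5$ they have traces $(-2,-2)$ or $(2,2)$. Hence $\chi=-1$.
- In $\mathrm{PSp}_6$ they have traces $(-2,5)$ or $(2,-3)$. Hence $\chi=1$.

A Klein four-group in $H$ would fix a subspace of $W$ of dimension $\frac14(5-3)$, respectively $\frac14(7+3)$. So $H$ contains no Klein four-group.

Every non-abelian finite simple group contains one, by the theorems of Burnside, Brauer–Suzuki and Feit–Thompson. Since $H\neq1$, it thus has a normal subgroup $A\ne1$ that is of order two or is an elementary abelian group of odd order. Such a subgroup of $\mathrm{PSp}_{2m}$ lies in a torus: in the second case it lifts to $\mathrm{Sp}_{2m}$ and is diagonal in a symplectic basis. Then $\mathfrak q^A\ne0$, against Lemma 4.1.2(2). ∎

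## 5. Actions without a dense orbit

We keep the notation and hypotheses of Theorem C. The variety $X$ is rationally connected by [GHS03].

Let $G'\supset G$ be a connected algebraic subgroup of $\mathrm{Bir}(X)$. It is linear and acts regularly on a smooth model $X'$. After shrinking $B$, we may assume that $B$ is smooth, that $\Gamma$ acts freely on it, and that $X$ is a $G$-stable open subset of $X'$. We identify $B$ with the image of $\{eH\}\times B$ in $X$. The group $\hat H$ preserves $B$ and acts on it through $\Gamma$.

### 5.1. The orbits do not grow

The use of the fixed locus of $H$ follows Luna and Richardson [LR79].

**Lemma 5.1.1.** *For $b\in B$, the orbit $Gb$ is open in $G'b$.*

*Proof.* We have $T_bX=\mathfrak g/\mathfrak h\oplus T_bB$ and $(T_bX)^H=T_bB$. So the closure of $B$ is an irreducible component of $(X')^H$. The connected linear group $Z_{G'}(H)^\circ$ acts on this component. The action is trivial, since otherwise $B$ would be ruled. Hence
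$$(\mathfrak g'\cdot b)^H=(\mathfrak g')^H\cdot b=0.$$
The $H$-submodule $\mathfrak g'\cdot b$ of $T_bX$ therefore equals $\mathfrak g/\mathfrak h$. ∎

### 5.2. The stabiliser does not vary

**Proposition 5.2.1.** *There is a faithful enlargement $(G',H')$ of $(G,H)$ such that $\hat H$ normalises $H'$.*

*Proof.* Let $\Omega$ be an algebraic closure of $\mathbb C(B)$, let $\eta\in B(\Omega)$ be the generic point, and let $H'\subset G'_\Omega$ be its stabiliser. By Lemma 5.1.1, $(G'_\Omega,H')$ is an enlargement of $(G_\Omega,H_\Omega)$.

For each $n\in\hat H$, choose $\sigma_n\in\mathrm{Gal}(\Omega/\mathbb C(B/\Gamma))$ with $\sigma_n(\eta)=n\eta$. Call a subgroup $M\subset G'_\Omega$ *compatible* if $\sigma_n(M)=nMn^{-1}$ for all $n$. The groups $G_\Omega$, $G'_\Omega$ and $H'$ are compatible.

We claim that every compatible closed subgroup $K$ with $H_\Omega\subset K\subset G_\Omega$ is reductive. The parabolic subgroup $P(K)\subset G_\Omega$ of (F1) is compatible. It corresponds to an $H$-fixed point of a flag variety of $G$, so it is defined over $\mathbb C$ by Lemma 2.2.1(2). Compatibility now says that $\hat H$ normalises $P(K)$, so $\hat H\subset P(K)$. As $\hat H$ is irreducible, $P(K)=G_\Omega$. This proves the claim.

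Proposition 3.1.1 thus applies to every compatible connected $Q\supset H'$. For $Q=G'_\Omega$, it shows that $R(G')$ fixes $B$ pointwise. A normal subgroup of $G'$ that fixes $B$ pointwise acts trivially on $G\cdot B=X$, so it is trivial. Hence $G'$ is semisimple. For $Q=P(H')$, we find that $R(Q)\subset H'$. Since $R_u(H')\subset R_u(Q)$, the group $H'/R(Q)$ is reductive.

Parabolic subgroups and connected reductive subgroups are rigid: over $\Omega$ they are conjugate to subgroups defined over $\mathbb C$. So $\mathfrak h'$ is an $\Omega$-point of the $G'$-orbit of a complex subalgebra in a Grassmannian of $\mathfrak g'$. This point is fixed by $H$. It lies in the open $G$-orbit, because $\mathfrak g_\Omega+\mathfrak h'=\mathfrak g'_\Omega$. By Lemma 2.2.1(2), $\mathfrak h'$ is defined over $\mathbb C$.

The finite cover $G'/H'^\circ H\to G'/H'$ is injective on the dense open subset $G/H$, so $H'=H'^\circ H$. Hence $H'$ is defined over $\mathbb C$, and compatibility says that $\hat H$ normalises it. The kernel of the action of $G'$ on $G'/H'$ is normal and fixes $B$ pointwise, so it is trivial. ∎

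## 6. The classification

### 6.1. The exceptions occur

**Lemma 6.1.1.** *The exceptions listed in Theorem A are primitive and not maximal.*

*Proof.* The affine group lies properly in the projective group. The groups $\mathrm{PGL}_m$, $\mathrm{SO}_m$ and $\mathrm{Sp}_{2m}$ are open in a projective space, a spinor variety and a Lagrangian Grassmannian, as in §4.4. Their two-sided actions are primitive since $\mathfrak q$ is the adjoint module.

In each row of the table, $G$ is a proper subgroup of $\mathrm{Aut}^\circ(Y)$. It remains to check the open orbits and their primitivity.

In (a), $G$ is transitive and $H$ is a maximal parabolic subgroup [Dem77].

In (b), the open orbits are the complexified symmetric $R$-spaces with the indicated isotropy algebras [KN64], and $\mathfrak q$ is $H$-irreducible. When $\mathfrak h$ has a factor $\mathfrak{so}_2$ in (b2), the two $\mathfrak h$-summands of $\mathfrak q$ are exchanged by $H$.

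In (c), $\mathfrak h$ is a maximal subalgebra.

In (d), the module is the trace-zero part of the Jordan algebra of Hermitian $3\times3$ matrices over a composition algebra of dimension $a=1,2,4,8$. The quadric is $\{\operatorname{tr}x^2=0\}$, of dimension $3a$. Let $\omega$ be a primitive cube root of unity, and let $H$ be the stabiliser of the point $[\operatorname{diag}(1,\omega,\omega^2)]$.

The group $H$ contains with finite index the stabiliser $M$ of the three diagonal idempotents. This subgroup has codimension $3a$, so the orbit is open. The group $H$ also contains the cyclic permutation of the coordinates. For $a\ne2$, the module $\mathfrak q$ is the sum of three pairwise non-isomorphic irreducible $M$-modules, permuted cyclically. So it is $H$-irreducible. For $a=2$, $M$ is a maximal torus of $\mathrm{PGL}_3$, and each of the two cyclic orbits of root spaces generates $\mathfrak{sl}_3$. In all cases the action is primitive. ∎

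### 6.2. Last step

*Proof of Theorem A.* Lemma 4.1.1 gives the three types, and Lemma 6.1.1 shows that the listed groups are not maximal. Conversely, let $G$ be semisimple, primitive and not maximal.

If $H$ is parabolic, then $G/H$ is complete, so every enlargement acts regularly on $G/H$. By [Dem77], $\mathrm{Aut}^\circ(G/H)$ is larger than $G$ only in (a1)–(a3).

If $H$ is irreducible, take a minimal enlargement. It is simple by Lemma 4.1.3. Proposition 4.2.1 treats the case where $H'$ is not parabolic, and §§4.3–4.6 treat the case where it is. ∎

*Proof of Theorem B.* Parts (1) and (2) are Lemma 3.2.1 and Corollary 3.1.2. For (3), let $G=E_8$, let $H$ be irreducible, and suppose that $(G',H')$ is a minimal enlargement. Let $P$ be as in (2). Since $G$ is maximal in the semisimple group $G'$, either $G'$ is simple or $G$ is the diagonal of $G'=G\times G$.

Suppose that $G'$ is simple. Then $P\ne G'$ by (L1), and $\mathfrak g'=\mathfrak{so}(V)$ for an irreducible $G$-module $V$. Since $G$ has an open orbit in $G'/P$, it follows from (L4) and (4.2) that $G'/P$ is the quadric in $\mathbb P(\mathfrak e_8)$. But $\dim\mathfrak e_8/\!/G=8>2$, so this quadric has no open orbit.

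Suppose that $G'=G\times G$. Then $P=G'$, because $H$ is irreducible. So $\mathfrak h'$ is reductive, and its two projections span $\mathfrak e_8$. By (L1), one of them is onto. By faithfulness $\mathfrak h'$ contains no factor, so it is the graph of an automorphism. It then meets the diagonal non-trivially, contradicting $\mathfrak g+\mathfrak h'=\mathfrak g'$. ∎

*Proof of Theorem C.* A connected algebraic subgroup of $\mathrm{Bir}(G/H)$ that commutes with $\Gamma$ acts faithfully on $X$ through the first factor. Conversely, let $G\subsetneq G'\subset\mathrm{Bir}(X)$, and take the enlargement of Proposition 5.2.1. Then $\Gamma$ acts on $G'/H'$ by right translations, which commute with $G'$. This proves the first assertion.

For the second, choose $G'$ of least dimension. The pair $(G',H'\hat H)$ is an enlargement of $(G,\hat H)$, and it becomes a minimal one after dividing by the finite kernel of the action. Since $H'\hat H/H'\simeq\Gamma\ne1$, the group $H'\hat H$ is disconnected, hence not parabolic. Proposition 4.2.1 concludes. ∎

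**Remark 6.2.1.** Take $G=\mathrm{SO}_m$, $H=\mathrm{SO}_{m-1}$ and $\Gamma=\mathbb Z/2$, and let $B$ be a double cover of $\mathbb P^1$ of positive genus. Theorem C then gives the maximality result for Umemura quadric fibrations of [FZ24].

For another family, take $G=\mathrm{PGL}_m$, with $H$ a maximal torus and $\hat H$ its normaliser. The action on $G/\hat H$ is primitive, since the Weyl group is transitive on the roots. Let $B$ be any non-ruled $\mathfrak S_m$-cover of $\mathbb P^r$. The generic fibre of $X\to\mathbb P^r$ is open in a Weil restriction of $\mathbb P^{m-1}$, so $X$ is rational.

We obtain a maximal subgroup $\mathrm{PGL}_m\subset\mathrm{Bir}(\mathbb P^{m^2-m+r})$ whose general orbits have codimension $r$. Its conjugacy class determines $B$ birationally, as a component of the fixed locus of $H$ in the open set $X$.
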